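\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{maintheorem}{Theorem}
\newtheorem{introcorollary}{Corollary}
\newtheorem{introproposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\title{The number of lines on a smooth surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth complex surface of degree $d\geq 3$ in $\PP^3$ contains at most $9d(d-2)$ lines. This lowers the leading coefficient $11$ in the bounds of Clebsch, Segre and Bauer--Rams. Under a finiteness assumption we obtain the bound $d(7d-12)$. We also characterize the Segre cubic and the Burkhardt quartic among nodal threefolds by their number of planes.
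\end{abstract}

\tableofcontents

\section{Introduction}

Let $S\subset \PP^3$ be a smooth complex surface of degree $d\geq 3$. A line on $S$ has self-intersection $2-d<0$, so $S$ contains only finitely many lines. It is a classical problem to estimate the largest possible number $M(d)$ of such lines. The results known to us are the following:
\begin{itemize}
\item $M(3)=27$ and $M(4)=64$ \cite{Seg,RS15}, and $M(5)\leq 127$ \cite{RS20}.
\item The Fermat surfaces give $M(d)\geq 3d^2$. Better examples are known in a few degrees \cite{CHM,BS,YZ}.
\item Every line lies in Salmon's flecnodal divisor, which gives $M(d)\leq 11d^2-24d$ \cite{Cle}.
\item Segre \cite{Seg} lowered this to $11d^2-28d+12$, and Bauer and Rams \cite{BR} to $11d^2-30d+18$.
\end{itemize}
These three general upper bounds have the same leading term, which dates from 1861. They leave open whether, for large $d$, the lines can account for almost the whole degree of the flecnodal divisor. We show that they cannot:

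\begin{maintheorem}[\ref{Thm: lines}]\label{main1}
For all $d\geq 3$ we have
\[ M(d)\leq \frac{d\,(27d^2-94d+84)}{3d-4}\,. \]
\end{maintheorem}

The right-hand side is at most $9d^2-19d+3$. In particular:

\begin{introcorollary}
For all $d\geq 3$ we have $3d^2\leq M(d)\leq 9d(d-2)$.
\end{introcorollary}

\begin{remark}
The proof takes place on the curve of pairs (point, tangent line) with contact of order at least four. This curve and its two degrees are classical, see \cite{Sal} and \cite[Ch.~11]{EH}. A line of $S$ contributes to the degree in $\PP^3$, but not to the degree in the Grassmannian. The second degree must therefore be carried by other components, and we show that these use up a fixed proportion of the first. To compare the two degrees we follow the second asymptotic direction along each component. Along a line of $S$, this direction was already used in \cite{Seg,BR} to count the lines meeting a given one.
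\end{remark}

We do not determine $M(d)$ for any $d\geq 5$. A candidate for a better bound comes from the classical count of lines with five-point contact:

\begin{introproposition}[\ref{Prop: five}]\label{main2}
Let $d\geq 5$. Assume that only finitely many lines of $\PP^3$ meet $S$ with multiplicity at least $5$ at some point. Then $S$ contains at most $d(7d-12)$ lines.
\end{introproposition}

A threefold in $\PP^4$ is \emph{nodal} if all its singular points are ordinary double points. The planes of such a threefold cut out lines on a general hyperplane section. For planes the Hessian replaces the flecnodal divisor, and we can say exactly when the resulting bound is attained:

\begin{maintheorem}[\ref{Thm: planes}]\label{main3}
A nodal threefold of degree $d\geq 3$ in $\PP^4$ contains at most $5d(d-2)$ planes. Equality holds if and only if it is the Segre cubic or the Burkhardt quartic.
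\end{maintheorem}

Section \ref{Sec: flecnodal} sets up the flecnodal curve. Theorem \ref{main1} and Proposition \ref{main2} are proved in Section \ref{Sec: lines}, and Theorem \ref{main3} in Section \ref{Sec: planes}. All varieties are defined over $\mathbb{C}$.

\subsection{The bounds in low degree}

Theorem \ref{main1} improves on the upper bounds listed above for every $d\geq 6$. The examples in the following table are Fermat surfaces or come from \cite{CHM,BS,YZ}.
\[
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
d & 6 & 7 & 8 & 9 & 10 & 12 & 20\\ \hline
\text{Examples} & 180 & 147 & 352 & 243 & 356 & 864 & 1600\\ \hline
\text{Theorem \ref{main1}} & 210 & 308 & 424 & 557 & 709 & 1066 & 3215\\ \hline
\text{Bauer--Rams} & 234 & 347 & 482 & 639 & 818 & 1242 & 3818\\ \hline
\end{array}
\]
For $d=3,4,6,8,12$ the number $d(7d-12)$ equals $27,64,180,352,864$, and each of these values is attained. This suggests the following:

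\begin{question}
Is $M(d)\leq d(7d-12)$ for all $d\geq 3$?
\end{question}

\section{The flecnodal curve}\label{Sec: flecnodal}

\subsection{The construction}

Let $S=\{f=0\}\subset\PP^3$ be smooth of degree $d\geq 3$. Let $G$ be the Grassmannian of lines in $\PP^3$, and let
\[ \FF=\{(p,\lambda)\in \PP^3\times G \mid p\in\lambda\}\,. \]
We write $H$ and $\sigma$ for the hyperplane class and the Pl\"ucker class, and for their pullbacks. The tangent spaces $T_p\lambda$ form a line bundle on $\FF$ of class $2H-\sigma$.

If $f|_\lambda$ vanishes to order at least $j$ at $p$, its $j$-th Taylor coefficient is a well-defined element of $(T_p^\vee\lambda)^{\otimes j}\otimes\OO(d)|_p$. We thus get closed subschemes
\[ \FF=Z_0\supset Z_1\supset Z_2\supset\cdots\,, \]
where $Z_{j+1}$ is the zero scheme in $Z_j$ of a section of a line bundle of class
\begin{equation}\label{Equ: classes}
j\sigma+(d-2j)H\,.
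\end{equation}
The points of $Z_j$ are the pairs with contact of order at least $j$. Since $S$ is smooth, $\TT:=Z_2$ is the $\PP^1$-bundle $\pi:\TT\to S$ of tangent directions. The subscheme $Z_3\subset \TT$ is cut out by the second fundamental form
\[ q\in \mathrm{H}^0\big(S,\Sym^2\Omega_S\otimes\OO_S(d)\big)\,. \]
We call $Z:=Z_4$ the \emph{flecnodal curve}. A point $p\in S$ is \emph{flat} if the quadratic form $q_p$ is zero.

We will use the following local description. Choose affine coordinates in which $S$ is the graph $z=g(x,y)$ of an analytic function. Then $\TT$ is locally $S\times\PP^1$. For $v=(v_1,v_2)$ put $\partial_v=v_1\partial_x+v_2\partial_y$. Expanding $g-z$ along the tangent line with direction $v$, we see that $Z$ is defined by the two binary forms
\begin{equation}\label{Equ: local}
q(v)=\partial_v^2g\,,\qquad c(v)=\partial_v^3g\,.
\end{equation}

\begin{lemma}\label{Lem: Z is a curve}
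The surface $S$ has finitely many flat points, and $Z$ is a local complete intersection of pure dimension one. In a chart as above, $\pi_\ast[Z]$ is the divisor of the resultant $\Res(q,c)$.
\end{lemma}

\begin{proof}
The Gauss map of $S$ is given by a base point free subsystem of $|(d-1)H|$, so it is finite. Its differential vanishes at the flat points, so it would contract any curve of flat points. This proves the first claim. Over the other points of $S$ the fibers of $Z\to S$ are finite.

By the Monge--Salmon--Cayley theorem \cite[Thm.~13]{Kol}, an irreducible surface that has a line with contact of order at least $4$ at its general point is covered by lines. Thus $\pi(Z)\neq S$ and $\dim Z\leq 1$. As $Z$ is locally cut out by two equations in the smooth threefold $\TT$, the second claim follows.

It suffices to check the last claim away from the flat points. There $Z_3\to S$ is finite and flat of degree $2$. Up to a unit, $\Res(q,c)$ is the determinant of multiplication by $c$ on $\pi_\ast\OO_{Z_3}$. The order of this determinant along a curve is the length of the cokernel $\pi_\ast\OO_Z$ at the generic point of the curve.
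\end{proof}

\subsection{Intersection numbers}

The following numbers are classical. We include the short computation.

\begin{lemma}\label{Lem: degrees}
We have $H\cdot[Z]=d(11d-24)$ and $\sigma\cdot[Z]=2d(d-3)(3d-2)$.
\end{lemma}

\begin{proof}
On $\TT$, the class $\sigma$ is that of the tautological quotient of $\pi^\ast\Omega_S(2)$. The Chern classes of $\Omega_S(2)$ are $c_1=dH$ and $c_2=d(d^2-2d+2)$. Thus
\[ H^3=0\,,\quad H^2\sigma=d\,,\quad H\sigma^2=d^2\,,\quad \sigma^3=c_1^2-c_2=2d(d-1)\,. \]
By (\ref{Equ: classes}) and Lemma \ref{Lem: Z is a curve} we have
\begin{align*}
[Z]&=\big(2\sigma+(d-4)H\big)\big(3\sigma+(d-6)H\big)\\
&=6\sigma^2+(5d-24)H\sigma+(d-4)(d-6)H^2\,.
\end{align*}
Multiplying by $H$ and by $\sigma$ gives the result.
\end{proof}

\section{The number of lines}\label{Sec: lines}

\subsection{The general bound}

\begin{theorem}\label{Thm: lines}
Let $S\subset \PP^3$ be a smooth surface of degree $d\geq 3$ with exactly $n$ lines. Then
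\[ (3d-4)\,n\leq d\,(27d^2-94d+84)\,. \]
\end{theorem}

The proof consists in evaluating the class
\[ A:=(3d-4)H-\sigma \]
on each component of $Z$. By Lemma \ref{Lem: degrees} the total is
\begin{equation}\label{Equ: total}
A\cdot[Z]=d\,(27d^2-94d+84)\,.
\end{equation}

\medskip\noindent\textbf{Step one: The components of $Z$.}
We call a component of $Z$ \emph{horizontal} if it is not a fiber of $\pi$. Each line $\ell\subset S$ gives a horizontal component $\tilde\ell=\{(p,\ell)\mid p\in\ell\}$. A fiber of $\pi$ can lie in $Z$ only over a flat point. We can therefore write
\begin{equation}\label{Equ: decomposition}
[Z]=\sum_{\ell\subset S}\tilde\ell+R+\sum_{p\text{ flat}}\phi_p\,\pi^{-1}(p)\,,
\end{equation}
where $\phi_p\geq 0$ and $R$ is an effective cycle with horizontal components. We make no assumption on the multiplicities in $R$. We have
\begin{equation}\label{Equ: A on lines}
A\cdot\tilde\ell=3d-4\,,\qquad A\cdot\pi^{-1}(p)=-1\,.
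\end{equation}

Let $J\subset\OO_S$ be the ideal generated by the coefficients of $q$. Its zeros are the flat points. For a horizontal component $\Gamma$ with normalization $N$, and a point $p\in S$, we put
\[ e_p(\Gamma):=\sum_{t\in N,\ t\mapsto p}\ord_t J\,,\qquad e(\Gamma):=\sum_p e_p(\Gamma)\,. \]
These numbers are finite by Lemma \ref{Lem: Z is a curve}. We extend $e_p$ and $e$ linearly to cycles.

\medskip\noindent\textbf{Step two: The second asymptotic direction.}

\begin{lemma}\label{Lem: horizontal}
Every horizontal component $\Gamma$ of $Z$ satisfies $A\cdot\Gamma\geq e(\Gamma)$.
\end{lemma}

\begin{proof}
Let $T$ be the pullback of $T_S$ to the normalization $N$ of $\Gamma$. Let $L\subset T$ be the line subbundle given by the map $N\to\TT$. The pullback of $q$ vanishes on a divisor $D$ of degree $e(\Gamma)$, so it defines a nowhere vanishing section of $\Sym^2T^\vee\otimes\OO_N(dH-D)$. This binary form vanishes on $L$. Locally on $N$ it is thus the product of an equation of $L$ and a second nowhere vanishing linear form. The kernels of the second factors glue to a line subbundle $L'\subset T$, possibly equal to $L$, and we have
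\begin{equation}\label{Equ: factorization}
\OO_N(D)\simeq (T/L)^\vee\otimes(T/L')^\vee\otimes\OO_N(dH)\,.
\end{equation}
The subbundle $L'$ defines a second map $N\to\TT\to G$. Let $s'$ be the degree of the pullback of $\sigma$ by this map. Since $\sigma$ is ample on $G$, we have $s'\geq 0$. From $K_S=(d-4)H$ we get
\[ \deg (T/L)^\vee=(d-2)H\cdot\Gamma-\sigma\cdot\Gamma\,,\qquad \deg (T/L')^\vee=(d-2)H\cdot\Gamma-s'\,. \]
Taking degrees in (\ref{Equ: factorization}) gives $e(\Gamma)=A\cdot\Gamma-s'$.
\end{proof}

\medskip\noindent\textbf{Step three: The flat points.}
The fibers in (\ref{Equ: decomposition}) contribute negatively to (\ref{Equ: total}). The next lemma shows that the branches of $R$ make up for this loss, however degenerate the flat point is.

\begin{lemma}\label{Lem: flat}
For every flat point $p$ we have $e_p(R)\geq\phi_p$.
\end{lemma}

\begin{proof}
Choose affine coordinates centered at $p$ with tangent plane $z=0$. Then $S$ is a graph $z=g(x,y)$, where $g$ vanishes to some order $m\geq 3$ at the origin. Put $\mu=m-2\geq 1$. We write $i(\cdot,\cdot)$ for the intersection multiplicity at the origin of the $(x,y)$-plane.

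All but finitely many constant directions $v\in\PP^1$ have the following properties:
\begin{enumerate}
\item[(a)] $\ord_t q(v)=\ord_t J$ for each point $t$ over $p$ on the normalization of each horizontal component of $Z$.
\item[(b)] The point $(p,v)\in\TT$ lies on no horizontal component of $Z$.
\item[(c)] The function $q(v)=\partial_v^2g$ has multiplicity exactly $\mu$ at $p$.
\end{enumerate}
After a linear change of $x,y$ we may assume that $v=(1,0)$ is such a direction. Put
\[ a=g_{xx}\,,\qquad b=g_{xy}\,,\qquad h=g_{yy}\,, \]
so that $J=(a,b,h)$ near $p$. Let $w$ be a general linear combination of $a,b,h$, and put $\psi=i(a,w)$. This number is finite because $p$ is an isolated zero of $J$. The function $w$ has multiplicity $\mu$, and has the same order as $J$ on each branch of $\{a=0\}$. Therefore
\begin{equation}\label{Equ: cube}
i(a,u)\geq 3\psi\qquad\text{for all } u\in J^3\,.
\end{equation}

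\emph{1) All horizontal components together.} By (a), the projection formula and Lemma \ref{Lem: Z is a curve}, we have
\[ e_p(R)+\sum_{\ell\ni p}e_p(\tilde\ell)=i\big(a,\Res(q,c)\big)\,. \]
Modulo $a$, the form $q$ factors as $v_2(2bv_1+hv_2)$. The resultant is multiplicative, so
\[ \Res(q,c)\equiv\pm\, c(1,0)\cdot c(h,-2b)\pmod a\,. \]
The surface $S\times\{v\}$ is transversal to the fiber $\pi^{-1}(p)$. By (b) it meets no other component of $Z$ at $(p,v)$. Since $Z$ is Cohen--Macaulay, the length of its intersection with $Z$ at this point is $\phi_p$. By (\ref{Equ: local}) this means that $i(a,c(1,0))=\phi_p$. Moreover $c(h,-2b)\in J^3$, because $c$ is a cubic form. Thus (\ref{Equ: cube}) gives
\begin{equation}\label{Equ: all}
e_p(R)+\sum_{\ell\ni p}e_p(\tilde\ell)\geq\phi_p+3\psi\,.
\end{equation}

\emph{2) The lines through $p$.} Let $\ell_1,\dots,\ell_r$ be the lines of $S$ through $p$, and put $\epsilon_j=e_p(\tilde\ell_j)$. These lines lie in the plane $z=0$, so they give distinct linear factors of $g$. Hence $r\leq m=\mu+2$.

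Blow up $p$, and let $p_j$ be the point where the strict transform of $\ell_j$ meets the exceptional curve. The strict transforms of $a$ and $w$ both vanish to order at least $\epsilon_j-\mu$ on the strict transform of $\ell_j$. Their intersection multiplicity at $p_j$ is therefore at least $\epsilon_j-\mu$. The points $p_j$ are distinct, so Noether's formula gives
\[ \psi\geq\mu^2+\sum_{j=1}^r(\epsilon_j-\mu)\,. \]
As $\mu\leq\mu^2\leq\psi$, we obtain
\[ \sum_{j=1}^r\epsilon_j\leq\psi+\mu(r-\mu)\leq\psi+2\mu\leq 3\psi\,. \]
Subtracting this from (\ref{Equ: all}) proves the lemma.
\end{proof}

\medskip\noindent\textbf{Step four: The count.}
By (\ref{Equ: decomposition}), (\ref{Equ: A on lines}) and Lemmas \ref{Lem: horizontal} and \ref{Lem: flat}, we have
\begin{align*}
A\cdot[Z]&=(3d-4)n+A\cdot R-\sum_p\phi_p\\
&\geq(3d-4)n+\sum_p\big(e_p(R)-\phi_p\big)\\
&\geq(3d-4)n\,.
\end{align*}
Together with (\ref{Equ: total}), this proves Theorem \ref{Thm: lines}. \qed

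\begin{remark}
Step three is needed even for the leading term. The Fermat surface has $6d$ flat points, each with $\phi_p=(d-2)(d-3)$. The fibers over them carry all of $\sigma\cdot[Z]$ up to a term of order $d^2$.
\end{remark}

\subsection{Five-point contact}

\begin{proposition}\label{Prop: five}
Let $d\geq 5$, and assume that the image of $Z_5$ in $G$ is finite. Then $S$ contains at most $d(7d-12)$ lines.
\end{proposition}

\begin{proof}
Let $E$ be the vector bundle on $G$ with fibers $\mathrm{H}^0(\lambda,\OO_\lambda(d))$, and let $s$ be the section given by $f$. Let $C\subset E$ be the bundle of cones formed by the binary forms that are divisible by the fifth power of a linear form. The projectivization of a fiber of $C$ is the birational image of $\PP^1\times\PP^{d-5}$ under $(l,u)\mapsto l^5u$, so it has degree $5(d-4)$. Thus $C$ has codimension $4$ in $E$, and has multiplicity $5(d-4)$ along the zero section.

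The variety $C$ is also the birational image of the subbundle of $E\times_G\FF$ consisting of the forms that vanish to order at least $5$ at the marked point. By the projection formula, $s(G)\cdot C$ is the top Chern class of the quotient by this subbundle. By (\ref{Equ: classes}) and Lemma \ref{Lem: degrees} we get
\[ s(G)\cdot C=\big(4\sigma+(d-8)H\big)\cdot[Z]=5d(d-4)(7d-12)\,. \]
By assumption $s(G)\cap C$ is finite. Each of its points contributes at least the multiplicity of $C$ at that point \cite[Cor.~12.4]{Ful}. In particular each line of $S$ contributes at least $5(d-4)$.
\end{proof}

\section{Planes on nodal threefolds}\label{Sec: planes}

We use the following known results.
\begin{itemize}
\item A pencil of plane curves of degree at least $2$ with irreducible general member has at most four members that are unions of lines \cite{Yuz}.
\item A nodal cubic threefold has at most $10$ nodes, with equality only for the Segre cubic \cite{Dol}. A nodal quartic threefold has at most $45$ nodes \cite{Var}, with equality only for the Burkhardt quartic \cite{JSV}.
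\item These two threefolds contain $15$ and $40$ planes respectively \cite{Hun}.
\end{itemize}

\begin{theorem}\label{Thm: planes}
A nodal threefold $X\subset\PP^4$ of degree $d\geq3$ contains at most $5d(d-2)$ planes. Equality holds if and only if $X$ is the Segre cubic or the Burkhardt quartic.
\end{theorem}

\noindent\textbf{Step one: The pencil on a plane.}
Let $\Pi=\{x_3=x_4=0\}$ be a plane in $X$. Write the equation of $X$ as $x_3P+x_4Q$, and consider the pencil of curves of degree $d-1$ spanned by $P|_\Pi$ and $Q|_\Pi$. Its base points are the nodes of $X$ on $\Pi$. At such a node the affine Hessian matrix has the block form
\[ \begin{pmatrix}0&B\\ B^t&\ast\end{pmatrix}, \]
where $B$ is the Jacobian matrix of $(P|_\Pi,Q|_\Pi)$. Hence $B$ is invertible. It follows that there are exactly $(d-1)^2$ base points, and that every member is smooth at them. So every member is reduced, and the general member is smooth.

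Near any other point of $\Pi$, after exchanging $x_3$ and $x_4$ if necessary, $X$ is the graph of a function $z\,\tau(x,y)+O(z^2)$. Here $\Pi=\{z=0\}$, and the level curves of $\tau$ are the members of the pencil. The Hessian of $X$ cuts out on $X$ the divisor of the Hessian determinant of this function, which is
\[ -z\,I+O(z^2)\,,\qquad I=\tau_y^2\tau_{xx}-2\tau_x\tau_y\tau_{xy}+\tau_x^2\tau_{yy}\,. \]
At a smooth point of a member, $I$ vanishes if and only if the point is a flex. The general member is smooth of degree at least $2$, so $I\neq0$. Thus the Hessian cuts out a divisor $\mathcal H\in|5(d-2)H|$ on $X$, and $\mathcal H$ contains every plane with multiplicity one. This proves the inequality.

\medskip\noindent\textbf{Step two: Reducible members.}
Assume that equality holds, so that $\mathcal H$ is the sum of the planes. Two planes through a smooth point of $X$ lie in its tangent hyperplane, and so meet in a line. Away from the base points, the divisor of $I$ is therefore the sum of the lines $\Pi\cap\Pi'$, where $\Pi'$ runs over the planes of $X$ that meet $\Pi$ in a line. We call these lines \emph{marked}.

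Let $\Pi'$ be such a plane, and choose coordinates so that $\Pi$ and $\Pi'$ span $\{x_4=0\}$. Then $\Pi'$ is a component of $\{x_4=P=0\}$, so the marked line lies in the member $\{P|_\Pi=0\}$. A third plane through this line would lie in the same tangent hyperplane and make the member non-reduced. Hence distinct planes give distinct marked lines. To count them, cut with a general hyperplane, which meets $\Pi$ in a line $\ell$ on a smooth surface. The number of marked lines is then
\[ \big(5(d-2)H-\ell\big)\cdot\ell=6(d-2)\,. \]

Let $\Phi$ be a member containing a marked line. Any other component of $\Phi$ meets this line at a point $p$ where $\Phi$ has multiplicity $\nu\geq 2$, and $p$ is not a base point. The function $I$ has multiplicity at least $3\nu-4\geq\nu$ at $p$, so at least $\nu$ marked lines pass through $p$. They all lie in $\Phi$, the only member through $p$, so they exhaust the branches of $\Phi$ at $p$. Thus all components of $\Phi$ are marked lines.

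If $k$ members contain a marked line, we get $k(d-1)=6(d-2)$, and so
\[ (d,k)\in\{(3,3),\,(4,4),\,(7,5)\}\,. \]
The last case is excluded by \cite{Yuz}.

\medskip\noindent\textbf{Step three: Counting nodes.}
The planes through a node correspond to lines on its projectivized tangent cone, which is a smooth quadric surface. Two of these planes meet in a line exactly when they belong to different rulings. In each plane, exactly $k$ marked lines pass through each base point. So a node that lies on some plane lies on exactly $k$ planes of each ruling. Hence $X$ has at least
\[ \frac{5d(d-2)(d-1)^2}{2k} \]
nodes. This number is $10$ for $d=3$ and $45$ for $d=4$. The results recalled at the start of the section now identify $X$, and they also give the converse. \qed

\end{document}
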